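\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rN}{\mathrm N}
\newcommand{\ri}{\mathrm i}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\res}{\mathrm{res}_c}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
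\newcommand{\fc}{\mathfrak c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\be}{\mathbf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\sw}{\mathsf w}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{$p$-adic $L$-functions associated to tensor products of finite slope families of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We show that cross-ratios of critical Rankin--Selberg values vary $p$-adically in finite slope families. From this we obtain, in every chamber of weights, a $p$-adic $L$-function in $n+1$ variables for the tensor product of $n$ Coleman families. Here either $n$ is $3$ or $4$, or $n$ is arbitrary and the tame levels are one. For $n=3$ this gives the four variable unbalanced triple product $p$-adic $L$-function.
\end{abstract}

\tableofcontents

\section{Introduction}

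This article is about the $p$-adic variation of critical $L$-values for which no cohomological integral formula is known. Our tool is a topological construction, which we call a modular symbol with twisted coefficients. It pairs a cohomology class for $\GL_{m+1}$ with one for $\GL_m$ when neither has compact support, and it works with $p$-adic coefficients. Applied to two Eisenstein classes it interpolates a product of several $L$-values, up to unknown periods. We show how to cancel the periods and how to extract a single factor.

Our motivation is the conjecture of J.~Coates, B.~Perrin-Riou and A.~Panchishkin (\cite{CPR}, \cite{Pa}). For a tensor product of $n$ families of modular forms it predicts a $p$-adic $L$-function of the $n$ weights and the cyclotomic variable, one for each chamber of weights. For $n=2$ this is known by work of H.~Hida in the ordinary case, and by \cite[Appendix by E.~Urban]{AI}, \cite{Lo} and \cite{GPR} in the finite slope case. For $n=3$ and \emph{balanced} weights, the cyclotomic variable was treated by S.~B\"ocherer and A.~Panchishkin (\cite{BP}), and M.-L.~Hsieh and S.~Yamana (\cite{HY}) constructed the four variable function for Hida families.

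For \emph{unbalanced} weights the existing constructions interpolate only the central value. They are due to M.~Harris and J.~Tilouine, H.~Darmon and V.~Rotger, and M.-L.~Hsieh for Hida families (\cite{HaT}, \cite{DR}, \cite{Hs}), and to F.~Andreatta and A.~Iovita for finite slope families (\cite{AI}; see \cite{GPR} for the removal of their assumption on the weights). The four variable function has remained conjectural even for Hida families; see \cite[\S 7.5]{HL}. For $n\ge4$ we know of no construction in the literature for families without complex multiplication.

\medskip

It may help to recall why the unbalanced case stops at three variables. If $f,g,h$ have weights with $k_1=k_2+k_3+2t$, the central value of $L(f\otimes g\otimes h,s)$ is essentially the square of the Petersson product $\langle f^\ast,\nabla^t(g)\,h\rangle$. Andreatta and Iovita give a meaning to $\nabla^t$ for $p$-adic $t$. But $t$ is determined by the weights, and the formula has no parameter left with which to move $s$.

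We now fix notation. Let $p$ be an odd prime, identify $\C$ with $\C_p$, and let $\cW$ be the rigid space over $\C_p$ of characters of $\Z_p^\ast$. We write $j+\chi$ for $z\mapsto z^j\chi(z)$, where $j\in\Z$ and $\chi$ has finite order. A \emph{Coleman family} is a primitive cuspidal finite slope family $\bff$, of tame level $N$ say, over a closed disc in $\cW$ centered at an integer. At every large integer $k$ of the disc it is the $p$-stabilization of a newform $f_k$ of level $N$. Let $\alpha$ be its $U_p$-eigenvalue and $\beta$ the other root of the Hecke polynomial, and put
$$\Omega(f_k):=\ri^k\Bigl(1-\frac\beta\alpha\Bigr)\Bigl(1-\frac{\beta}{p\alpha}\Bigr)\langle f_k,f_k\rangle .$$
We also write $f_k$ for the associated Galois representation, and attach to it the pairs $(0,\alpha)$ and $(k-1,\beta)$. A sum $M$ of twisted tensor products of such representations then carries a list of pairs $(h_a,\alpha_a)$, each consisting of a Hodge number and a Frobenius eigenvalue at $p$. The twist $M(-u)$ has the pairs $(h_a+u,p^u\alpha_a)$. For a finite set $S$ of primes different from $p$ we set
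$$L^\ast(M,j,\chi):=\mathcal E_p(M,j,\chi)\cdot\prod_{h_a<j}\frac{(j-h_a-1)!}{(2\pi \ri)^{j-h_a}}\cdot L^S(M\otimes\chi^{-1},j).$$
Here $L^S$ has the Euler factors at $S$ removed and, $G(\chi)$ being the Gauss sum,
$$\mathcal E_p(M,j,\chi):=\begin{cases}\prod_{h_a<j}(1-p^{j-1}/\alpha_a)\prod_{h_a\ge j}(1-\alpha_a/p^j)&\text{if }\chi=1,\\[1mm] \prod_{h_a<j}G(\chi)\,(p^{j-1}/\alpha_a)^r&\text{if $\chi$ has conductor }p^r>1.\end{cases}$$

Let $\bff_1,\dots,\bff_n$ be Coleman families of tame levels $N_i$ over discs $U_i$, and let $U=\prod U_i$. To an integer point $x=(k_i)$ of $U$ we attach the vector $w=(k_i-1)$ and the representation $M_x=\bigotimes_if_{i,k_i}$, which has weight $\sw=\sum w_i$. A \emph{chamber} is a connected component $\fc$ of the complement in $\R_{>0}^n$ of the hyperplanes $\epsilon\cdot w=0$, for $\epsilon\in\{\pm1\}^n$. If $w\in\fc$, the critical integers of $M_x$ are those with $|2j-\sw-1|<\min_\epsilon|\epsilon\cdot w|$. The exponents $e_i\ge0$ in D.~Blasius' period (\cite{Bl}) are given by the following identity on $\fc$:
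\begin{equation}\label{eq:ei}
\frac14\sum_{\epsilon\in\{\pm1\}^n}|\epsilon\cdot w|=\sum_ie_iw_i .
\end{equation}

A \emph{splitting} is a partition of $\{1,\dots,n\}$ into two non-empty sets $I,I'$, which for $n\le4$ are required to have at most two elements. It is \emph{$C$-regular} at $x$ if $|\epsilon\cdot w|\ge C$ for all $\epsilon\in\{\pm1\}^n$ and for all non-zero $\epsilon\in\{0,\pm1\}^n$ supported on $I$ or on $I'$. We call $x$ \emph{$C$-generic} if $w\in\fc$ and any two indices are separated by a splitting which is $C$-regular at $x$. This excludes only points of $\fc$ within a bounded distance of finitely many hyperplanes.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and assume that $n\le4$ or that $N_1=\dots=N_n=1$. Let $S$ contain the primes dividing $(p-1)N_1\cdots N_n$, and let $\fc$ be a chamber. There are a constant $C$, a non-zero $d\in\cO(U)$ and a unique function
$$\cL_p^{\fc}(\bff_1,\dots,\bff_n)\in d^{-1}\cO(U\times\cW)$$
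with the following property. For every $C$-generic $x$ we have $d(x)\neq0$ and, for every critical integer $j$ of $M_x$ and every finite order character $\chi$ of $\Z_p^\ast$,
$$\cL_p^{\fc}(\bff_1,\dots,\bff_n)(x,j+\chi)=\frac{L^\ast(M_x,j,\chi)}{\prod_i\Omega(f_{i,k_i})^{e_i}}.$$
\end{theorem}

There is no hypothesis on the slopes, the characters, the residual representations or the root numbers. For $n=3$, the splittings $\{1,2\}\sqcup\{3\}$ and $\{1,3\}\sqcup\{2\}$ give:

\begin{corollary}\label{cor:triple}
For any three Coleman families there is a meromorphic function on $U\times\cW$, with poles only in the weight variables, whose value at $(k_1,k_2,k_3,j+\chi)$ is
$$L^\ast(f_{1,k_1}\otimes f_{2,k_2}\otimes f_{3,k_3},j,\chi)\big/\Omega(f_{1,k_1})^2$$
for all $\chi$ and all $k_2+k_3-1\le j\le k_1-1$, as soon as $k_2$, $k_3$ and $k_1-k_2-k_3$ are large enough.
\end{corollary}

In the self-dual case, the restriction of this function to the central hyperplane interpolates the values whose square roots appear in \cite{AI}. For $n=4$ the theorem gives five variable $p$-adic $L$-functions of degree $16$.

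The assumption on the levels for $n\geq 5$ serves only to know that regular tensor products are automorphic. We should also say what is not proved. The interpolation formula is not established at small weights, such as weight one. We do not determine $d$, do not restore the Euler factors at $S$, and do not estimate the growth in the cyclotomic variable.

The strategy comes from S.-Y.~Chen (\cite{Ch}). He proved that cross-ratios of critical Rankin--Selberg values are algebraic, and deduced Blasius' conjecture in regular weights by replacing the forms one at a time by forms with complex multiplication. Theorem \ref{thm:cross} is a $p$-adic analogue of his cross-ratio formula. The use of Eisenstein classes in these modular symbols goes back to J.~Mahnkopf (\cite{Ma}). For the $p$-adic theory of the symbols see \cite{KMS}, \cite{Ja} and \cite{LS}, from which we take the use of the open orbit at $p$. We rely on the local results of \cite{LLSS} and \cite{JLS}. The new ingredients are the pairing of two finite slope Eisenstein families and the relation (\ref{eq:cube}), which removes the poles in the cyclotomic variable and reaches the central values.

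\medskip

The article is organized as follows. Chapter \ref{sec:symbols} introduces the twisted modular symbols. In Chapter \ref{sec:families} we apply them to overconvergent cohomology. Chapter \ref{sec:cross} interpolates the cross-ratios. In Chapter \ref{sec:L} we treat products in which all families but one have complex multiplication, and then prove Theorem \ref{thm:main}.

\section{Modular symbols with twisted coefficients.}\label{sec:symbols}

The purpose of this chapter is to restrict a cohomology class for $G=\GL_{m+1}$, with no support condition, to a \emph{compactly supported} class for $H=\GL_m$. This becomes possible after twisting the coefficients by a character which has non-trivial monodromy wherever the cycle of $H$ meets the boundary.

\subsection{The twisting character.}

We embed $H$ in $G$ by $h\mapsto\mathrm{diag}(h,1)$, and write $b_1,\dots,b_{m+1}$ for the standard basis. In any general linear group, $\rN$ is the upper unipotent subgroup and $\bar B$ the lower Borel subgroup. Let $\be=\prod\be_v$ be the standard character of $\A/\Q$. Fix a prime $\ell\notin S\cup\{p\}$ and an integer $\mu\ge1$. Note that $2\in S$.

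Let $K_r=\prod K_{r,v}\subset\GL_r(\A_f)$, where $K_{r,v}=1+v^\mu \mathrm M_r(\Z_v)$ for $v\in S\cup\{\ell\}$, the group $K_{r,p}$ is the upper Iwahori subgroup $\Iw$, and $K_{r,v}=\GL_r(\Z_v)$ otherwise. Everything in this chapter also holds with smaller levels at $p$. Define a character of $K_r$ by
$$\psi(k):=\prod_{v\in S}\be_v\Bigl(v^{-2\mu}\sum_ak_{a,a+1}\Bigr)\cdot\be_\ell\Bigl(\ell^{-2\mu}\sum_ak_{a+1,a}\Bigr).$$
Its local factors are conjugates of the characters used by R.~Howe and F.~Rodier (\cite{Ro}). What matters here is that the factor at $\ell$ is transposed.

\begin{lemma}\label{lem:monodromy}
Let $g\in G(\A_f)$, let $0\ne W\subsetneq\Q^{m+1}$ be a subspace, and let $N_Q$ be the unipotent radical of its stabilizer $Q$. Suppose that $g_v^{-1}W_v\subset\Q_v^m$ for some $v\in S$, or that $b_{m+1}\in g_\ell^{-1}W_\ell$. Then $\psi$ is non-trivial on $K_{m+1}\cap g^{-1}N_Q(\Q)g$.
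\end{lemma}

\begin{proof}
As $N_Q(\Q)$ is dense in $N_Q(\A_f)$, we may work at the given prime $v$. Let $W_0=g_v^{-1}W_v\cap\Z_v^{m+1}$. The local group consists of the elements $1+v^\mu X$ with $X\in\mathrm{Hom}(\Z_v^{m+1}/W_0,W_0)$. For $v\in S$ the value of $\psi$ on such an element is $\be_v(v^{-\mu}\mathrm{tr}\,\Xi X)$, where $\Xi$ is the nilpotent matrix with $\Xi b_a=b_{a+1}$. If this value is always $1$, then $W_0/vW_0$ is stable under $\Xi$. It then contains $b_{m+1}$, contrary to the assumption. For $v=\ell$ we find that $W_0/\ell W_0$ is stable under ${}^t\Xi$. This is impossible because $b_{m+1}$ is a cyclic vector for ${}^t\Xi$.
\end{proof}

\subsection{Restriction with compact supports.}

Put
$$X_r:=\GL_r(\Q)\backslash\GL_r(\A)/K_r\R_{>0}\mathrm{SO}(r),\qquad Y:=H(\Q)\backslash H(\A)/K_m\mathrm{SO}(m).$$
The manifold $Y$ is oriented and has dimension $q_{m+1}+q_m$, where $q_r=\lfloor r^2/4\rfloor$. It has natural maps $\iota\colon Y\to X_{m+1}$ and $Y\to X_m$.

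The faces of the Borel--Serre compactification of $X_{m+1}$ are indexed by pairs $(P,g)$, with $P$ a proper rational parabolic subgroup and $g\in G(\A_f)$. Let $\partial_0$ be the union of the faces for which $\psi$ is non-trivial on $K_{m+1}\cap g^{-1}N_Q(\Q)g$ for \emph{every} maximal parabolic $Q\supset P$. This condition is preserved on enlarging $P$, so $X^\circ:=X_{m+1}\cup\partial_0$ is open.

\begin{lemma}\label{lem:closure}
The map $\iota$ is proper, and $\iota(Y)$ has compact closure in $X^\circ$.
\end{lemma}

\begin{proof}
After passing to a subsequence, a sequence in $Y$ is represented by elements $(n_\nu t_\nu,h)$, with $h\in H(\A_f)$ fixed, $n_\nu\in\rN(\R)$ bounded, and $t_\nu$ diagonal in a Siegel cone. Passing to a further subsequence, we can insert $b_{m+1}$ in the ordered basis $b_1,\dots,b_m$ so that $\mathrm{diag}(t_\nu,1)$ lies in a Siegel cone for the resulting Borel subgroup $B'$ of $G$. If $t_\nu$ leaves every compact set, so does the image of the sequence. Its limit points lie in faces $(P,h)$ with $P\supset B'$. A maximal parabolic containing $B'$ stabilizes a coordinate subspace, and such a subspace either lies in $\Q^m$ or contains $b_{m+1}$. Now apply Lemma \ref{lem:monodromy}.
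\end{proof}

Let $D$ be either a finite dimensional continuous $p$-adic representation of $\Iw$, or a module of locally analytic distributions as in \S\ref{sec:oc}. Let $D_\psi$ be the associated local system, twisted so that its sections transform by $\psi$ away from $p$.

\begin{lemma}\label{lem:clean}
We have $\rH^\bullet(\partial_0,D_\psi)=0$.
\end{lemma}

\begin{proof}
The projection to the reductive Borel--Serre compactification maps $\partial_0$ properly onto its image. Its fibers on the face $(P,g)$ are nilmanifolds with fundamental group $\Gamma_P=N_P(\Q)\cap gK_{m+1}g^{-1}$. For a maximal $Q\supset P$ the subgroup $\Gamma_Q\subset\Gamma_P$ is normal and abelian. By the Leray and Hochschild--Serre spectral sequences, it is enough to find $\gamma\in\Gamma_Q$ such that $\gamma-1$ is invertible on $D_\psi$.

By the definition of $\partial_0$, some $\gamma$ acts as $\zeta u$, with $\zeta\ne1$ a root of unity of order prime to $p$ and $u\in\Iw$ unipotent. On a finite dimensional representation, and on each Banach module of functions with a fixed radius of analyticity, $u^{p^r}$ tends to $1$ in operator norm. Since $|\zeta^{p^r}-1|=1$, the operator $(\zeta u)^{p^r}-1$ is invertible for large $r$. Hence so is its factor $\zeta u-1$. This property passes to duals and to limits.
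\end{proof}

\begin{definition}
We denote by $\res$ the composite
$$\rH^\bullet(X_{m+1},D_\psi)\cong\rH^\bullet(X^\circ,\partial_0;D_\psi)\lra\rH_c^\bullet(Y,D_\psi).$$
The isomorphism comes from Lemma \ref{lem:clean} and the restriction from Lemma \ref{lem:closure}. It is functorial in $D$ and compatible with shrinking the level at $p$.
\end{definition}

\subsection{The symbol of two automorphic classes.}

\begin{proposition}\label{prop:integral}
Let $V,V'$ be algebraic representations of $G,H$. Let $\omega$ and $\omega'$ be closed differential forms on $X_{m+1}$ and $X_m$, with values in $V^\vee_\psi$ and $V'^\vee_{\psi^{-1}}$, whose coefficients are automorphic forms and whose degrees add up to $\dim Y$. For every morphism $v$ from the tensor product of these local systems on $Y$ to $\C$,
$$\int_Yv\bigl(\res[\omega]\cup[\omega']\bigr)=\int_Yv(\iota^\ast\omega\wedge\omega').$$
Moreover, if $E$ and $E'$ are coefficients of $\omega$ and $\omega'$, and $\eta$ is a Hecke character, then
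$$\int_{H(\Q)\backslash H(\A)}E(h)E'(h)\eta(\det h)|\det h|^s\,dh$$
converges for all $s$. For $\mathrm{Re}(s)$ large it equals the integral over $\rN(\A)\backslash H(\A)$ obtained on replacing $E$ and $E'$ by their Whittaker coefficients for $\be$ and $\be^{-1}$.
\end{proposition}

\begin{proof}
Let $(P,g)$ be a face of $\partial_0$ and let $Q\supset P$ be maximal. The constant term of $E$ along $Q$ vanishes on $G(\R)g$, since right translation by $K_{m+1}\cap g^{-1}N_Q(\Q)g$ both fixes it and multiplies it by $\psi$. By the approximation of an automorphic form by its constant terms (\cite[I.2]{MW2}), $E$ and its derivatives are rapidly decreasing near each point of $\partial_0$. Together with Lemma \ref{lem:closure} this proves the convergence.

The rapidly decreasing forms give a fine resolution, on the Borel--Serre compactification, of the extension by zero of the local system (\cite[Theorem 5.2 and its proof]{Bo}). So do the forms vanishing near the boundary. Taking sections over $X^\circ$, we get $\omega=\omega_0+d\omega_1$, where $\omega_0$ vanishes near $\partial_0$ and $\omega_1$ is rapidly decreasing near each point of $\partial_0$. Then $\res[\omega]=[\iota^\ast\omega_0]$. As $\omega'$ has moderate growth, the first formula follows from Stokes' theorem.

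If $g\in G(\A)$ has last row $(0,\dots,0,1)$, Lemma \ref{lem:monodromy} shows in the same way that the constant terms of $E$ along all upper triangular maximal parabolics vanish at $g$. This is all that is needed for the Fourier expansion $E(h)=\sum_{\gamma\in\rN(\Q)\backslash H(\Q)}W_E(\gamma h)$. The usual unfolding gives the last assertion.
\end{proof}

\subsection{The local integrals at the twisted primes.}

Let $v\in S\cup\{\ell\}$. Let $\pi_v,\pi'_v$ be representations of $G(\Q_v),H(\Q_v)$ induced from irreducible generic representations, and assume they are unramified principal series if $v=\ell$. Consider Whittaker functions $W,W'$ of $\pi_v,\pi'_v$ for $\be_v,\be_v^{-1}$ which transform by $\psi,\psi^{-1}$. Put $\sd=\mathrm{diag}(v^{-2\mu m},\dots,v^{-2\mu})\in H(\Q_v)$. We set $\lambda_v(W)=W(\sd)$ for $v\in S$ and $\lambda_\ell(W)=\widetilde W(\sd)$, where $\widetilde W(g)=W(w_0\,{}^tg^{-1})$ and $w_0$ is the long Weyl element. We use the same notation for $W'$.

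\begin{lemma}\label{lem:local}
Let $\eta$ be an unramified character. Up to a positive constant depending only on $v,m,\mu$, the integral of $WW'\cdot\eta\circ\det$ over $\rN(\Q_v)\backslash H(\Q_v)$ is
$$\eta(\det\sd)\,\lambda_v(W)\lambda_v(W')\qquad\text{if }v\in S,$$
$$\eta(\det\sd)^{-1}\lambda_\ell(W)\lambda_\ell(W')\,\frac{L(\frac12,\pi_\ell\times\pi'_\ell\eta)}{L(\frac12,\pi_\ell^\vee\times\pi_\ell'^\vee\eta^{-1})}\qquad\text{if }v=\ell.$$
If $\mu$ is large enough, there are such $W,W'$ with $\lambda_v(W)\lambda_v(W')\ne0$.
\end{lemma}

\begin{proof}
Let $v\in S$. We show that $W|_H$ is supported on $\rN\sd K_{m,v}$, which gives the first formula. Suppose $W(\sd tk)\ne0$, with $t\in H(\Q_v)$ diagonal and $k\in H(\Z_v)$. Compute $W(\sd tuk)$, for $u\in\rN\cap K_{m+1,v}$, by moving $u$ to the left and to the right. We find that the part of $k\Xi k^{-1}$ below the diagonal is congruent modulo $v^\mu$ to $\sum_a(t_a/t_{a+1})E_{a+1,a}$. Hence the rows $\rho_a$ of $k\in G(\Z_v)$ satisfy
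$$\rho_{a+1}\Xi\equiv(t_a/t_{a+1})\rho_a\pmod{v^\mu,\ \rho_{a+1},\dots,\rho_{m+1}}.$$
We have $t_{m+1}=1$ and $\rho_{m+1}={}^tb_{m+1}$. By descending induction, $t_a$ is a unit and $t_a\rho_a\equiv{}^tb_a$ modulo $v^\mu$ and the later basis vectors. Thus $tk\in\rN(\Z_v)K_{m,v}$, as claimed.

For $v=\ell$ apply this argument to $\widetilde W,\widetilde W'$, and use the local functional equation of \cite{JPSS}.

Finally, let $v\in S$ and choose a Whittaker function $W_0$ with $W_0(1)=1$. The group $J=\sd K_{m+1,v}\sd^{-1}$ equals $(J\cap\rN)(J\cap\bar B)$. The conjugate of $\psi$ is the Whittaker character on the first factor and is trivial on the second, and the second factor fixes $W_0$ for large $\mu$. So the projection of $W_0$ to this character of $J$ has value $1$ at the identity. Its translate by $\sd^{-1}$ is the required $W$. The same argument applies to $W'$ and at $\ell$.
\end{proof}

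\section{Applications to finite slope families on $\GL_m$.}\label{sec:families}

Here we evaluate the symbols of Chapter \ref{sec:symbols} on $p$-adic families of Eisenstein classes. The result is Theorem \ref{thm:pairing}. All objects are defined over a finite extension of $\Q_p$, and we extend scalars to $\C_p$ without comment. From now on we fix a connected component $\cW_0$ of $\cW$.

\subsection{Nested families.}

A \emph{polydisc} $\cP$ is a product of closed discs in $\cW$ centered at integers. All our density statements are instances of the following remark.

\begin{lemma}\label{lem:dense}
Take finitely many affine linear forms whose linear parts are all positive at some real point. The integer points of $\cP$ at which these forms exceed a given bound are Zariski dense in every polydisc contained in $\cP$.
\end{lemma}

\begin{proof}
The real point may be taken to be an integer vector $y_1$. Every integer point $y$ is the $p$-adic limit of the points $y+(p-1)p^ry_1$.
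\end{proof}

A \emph{pure family} over $\cP$ is a Tate twist of a tensor product, possibly empty, of Coleman families. The weights and the twist are integral affine linear functions of the coordinates. A \emph{family} $\Pi$ is a direct sum of pure families. Its Hodge numbers $h_a$ are affine linear functions of $y\in\cP$. The quantities $F_a=p^{-h_a}\alpha_a$ are units of $\cO(\cP)$, so they have constant valuation. The Frobenius polynomials at primes outside $S\cup\{p\}$ have coefficients in $\cO(\cP)$.

At $v\in S$, the action of inertia together with the monodromy operator is independent of the classical point $y$, up to isomorphism. This is well known for a primitive Coleman family (see \cite{Sa}), and it is preserved by sums and tensor products.

\begin{definition}
A family $\Pi$ of rank $m$, with a numbering of its Hodge numbers, is \emph{nested} if:
\begin{itemize}
\item[a)] the linear parts of the weights and of the gaps $h_{a+1}-h_a$ are all positive at some real point;
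\item[b)] for each $a$, the numbers $h_a$ and $h_{m+1-a}$ belong to the same pure summand;
\item[c)] at integer points with large gaps, each pure summand corresponds at all places to an isobaric automorphic representation.
\end{itemize}
An integer point is \emph{good} if all the gaps are at least $C_0$. Here $C_0$ is taken so large, in terms of $m$ and of the Coleman families, that at good points c) applies and
$$v_p(\alpha_{a+1})>v_p(\alpha_a)+1,\qquad h_{a+1}-h_a>v_p\Bigl(\prod_bF_b^{m-b}\Bigr)\qquad\text{for all }a.$$
\end{definition}

Let $\Pi,\Pi'$ be nested families over $\cP$ of ranks $m+1$ and $m$. A point $(y,j+\chi)$ of $\cP\times\cW_0$ is \emph{admissible} if $y$ is good for both families and
\begin{equation}\label{eq:interlace}
h_a+h'_b<j\iff a+b\le m+1 .
\end{equation}
For any family $M$ put $Q_\ell(M,\kappa)=\prod_\gamma\bigl(1-\kappa(\ell)/\ell\gamma\bigr)$, where $\gamma$ runs over the eigenvalues of geometric Frobenius at $\ell$. This is an analytic function on $\cP\times\cW$. We write
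$$L^\ast_\ell(M,j,\chi):=Q_\ell(M,j+\chi)\,L^\ast(M,j,\chi).$$
This quantity is multiplicative in direct sums, and $L_\ell^\ast(M(-u),j+u,\chi)=L_\ell^\ast(M,j,\chi)$.

\begin{theorem}\label{thm:pairing}
There are $\cO(\cP)$-modules $\bH(\Pi)$, $\bH(\Pi')$ and a pairing
$$\cI\colon\bH(\Pi)\times\bH(\Pi')\lra\cO(\cP\times\cW_0)$$
such that at every admissible point
$$\cI(\Phi,\Phi')(y,j+\chi)=c_y(\Phi)\,c'_y(\Phi')\,a_\infty(y,j)\,L^\ast_\ell(\Pi_y\otimes\Pi'_y,j,\chi).$$
The factors have the following properties.
\begin{itemize}
\item[i.] The number $a_\infty(y,j)$ is non-zero. For fixed $S,\ell,\mu,\cW_0$ it depends only on the Hodge numbers of $\Pi_y$, $\Pi'_y$ and on $j$ modulo $4$.
\item[ii.] The linear forms $c_y$ and $c'_y$ do not depend on $j$ or $\chi$. Each depends on the other family only through its Hodge numbers. For a given good $y$ they are non-zero when $\mu$ is large enough.
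\end{itemize}
\end{theorem}

The proof is given in \S\ref{sec:proofpairing}. In the two preparatory sections $\Pi$ is a nested family of any rank $m$, and $\psi$ may be replaced by $\psi^{-1}$.

\subsection{The classical Eisenstein classes.}

Let $y$ be good. Write $L(\Pi_y,s)=\prod L(\sigma_i,s)$ with $\sigma_i$ cuspidal, ordered by decreasing exponent. Put $\pi_y=\Ind(\bigotimes\sigma_i)\otimes|\det|^{(m-1)/2}$, the full induced representation. Let $V_y$ be the algebraic representation of highest weight $(a-1-h_a)_{a}$.

By condition b), $\pi_{y,\infty}$ is the irreducible generic representation with cohomology in $V_y^\vee$ described in \cite[\S\S1.1, 2.1]{JLS}. It is determined by the Hodge numbers, because a summand of odd rank is a Tate twist. Its $(\mathfrak g,\R_{>0}\mathrm{SO}(m))$-cohomology starts in degree $q_m$. We denote the group in this degree by $\rH_\infty(y)$. It is a line for odd $m$. For even $m$ it is the sum of two lines, one for each character of $\pi_0(\GL_m(\R))$.

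\begin{proposition}\label{prop:eis}
Eisenstein series embed $\pi_y$ in the space of automorphic forms, and the Whittaker coefficient is non-zero on the image. In the direct limit over all levels, the generalized eigenspace of $\rH^{q_m}(X_m,V_y^\vee)$ for the unramified Hecke eigenvalues of $\pi_y$ is $\pi_{y,f}\otimes\rH_\infty(y)$.
\end{proposition}

\begin{proof}
The intervals spanned by the Hodge numbers of the $\sigma_i$ are strictly nested, so they have different lengths. Hence no $\sigma_i$ is the twist of another by a power of $|\det|$. By \cite{MW1}, the Eisenstein series are holomorphic at our point of the closed positive chamber, and no residual representation of a Levi subgroup has this cuspidal support. The Whittaker coefficient is a product of local Jacquet integrals divided by $\prod_{i<i'}L(1,\sigma_i\times\sigma_{i'}^\vee)$, and these values are finite and non-zero (\cite{Sh}).

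The cohomology of $X_m$ is computed by automorphic forms (\cite[Theorem 18]{Fr}), and these decompose according to their cuspidal support (\cite{FS}). By the Jacquet--Shalika classification, our eigenvalues select a single support. By the previous paragraph, Franke's filtration on this summand has a single step. So \cite[Theorem 14]{Fr} identifies the summand with $\Ind(\bigotimes\sigma_i\otimes\C[\mathfrak a])\otimes|\det|^{(m-1)/2}$. Here $\mathfrak a$ is the Lie algebra of the split center of the Levi subgroup, modulo scalars, and it acts on $\C[\mathfrak a]$ by differentiation.

Now apply \cite[III.3.3]{BW} to this representation and to $\pi_y$. The two answers have the same Levi factor, tensored with $\rH^\bullet(\mathfrak a,\C[\mathfrak a])=\C$ and with $\rH^\bullet(\mathfrak a,\C)=\bigwedge^\bullet\mathfrak a^\ast$ respectively. Therefore the inclusion of $\pi_y$ induces an isomorphism in the lowest degree $q_m$.
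\end{proof}

\subsection{The overconvergent classes.}\label{sec:oc}

Define a character $\delta=(\delta_a)$ of $\bar B(\Q_p)$ with values in $\cO(\cP)^\ast$ by
$$\delta_a(p)=F_a,\qquad\delta_a(z)=z^{a-1-h_a}\quad(z\in\Z_p^\ast).$$
Let $\cD$ be the continuous dual of the module of locally analytic functions $\phi$ on $\bar B(\Q_p)\Iw$ with $\phi(bg)=\delta(b)\phi(g)$. We extend such functions by zero to $\GL_m(\Q_p)$, which acts by right translation. Put $t=\mathrm{diag}(p^{m-1},\dots,p,1)$. The usual compact operator $U_t$ is given on cochains by
\begin{equation}\label{eq:Ut}
(U_t\Phi)(g)(\phi)=\delta(t)\sum_{u\in\rN(\Z_p)/t\rN(\Z_p)t^{-1}}\Phi(gut)\bigl(((ut)^{-1}\phi)|_{\bar B\Iw}\bigr).
\end{equation}

At a good point $y$, the character $\delta$ is the product of the highest weight of $V_y$ and an unramified character $\delta^{\rm sm}$. The unnormalized induction of $\delta^{\rm sm}$ has Satake parameters $p^{(1-m)/2}\alpha_a$. No ratio of these equals $p$, so the induction is irreducible and we identify it with $\pi_{y,p}$. Let $\phi_0\in\pi_{y,p}^{\Iw}$ be supported on $\bar B\Iw$, with $\phi_0(1)=1$. Since the $v_p(\alpha_a)$ are strictly increasing, $\delta^{\rm sm}(t)$ is a simple eigenvalue of $[\Iw\,t\,\Iw]$, with eigenvector $\phi_0$.

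We use the following facts from \cite{AS} and \cite[\S\S3, 4]{Ha}. Locally on $\cP$, the slope $\le h$ part of the cohomology of $\cD_\psi$ is computed by a perfect complex whose formation commutes with base change. The cohomology groups glue to coherent sheaves on the spectral variety of $U_t$. At an integer point where all the gaps exceed $h$, specialization to $V_y^\vee$ is an isomorphism in slope $\le h$.

Consider the eigensystem given by $\Pi$ at the primes outside $S\cup\{p,\ell\}$ and by $U_t=\delta(t)$. By these facts and Proposition \ref{prop:eis}, its generalized eigenspace in $\rH^{q_m}(X_m,\cD_{y,\psi})$ at a good point is
$$\rH(y):=\phi_0\otimes(\pi_{y,f}^{p})^{\psi}\otimes\rH_\infty(y),$$
and this is a true eigenspace. Its dimension does not depend on $y$. Indeed, for $v\in S\cup\{\ell\}$ the representation $\pi_{y,v}$ is induced from segments which are independent of $y$ up to order and unramified twists. So its restriction to $\GL_m(\Z_v)$ is independent of $y$.

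In degree $q_m$, the subsheaf on which the Hecke operators act through our eigensystem is a coherent sheaf on the graph of $\delta(t)^{-1}$, that is, on $\cP$. We define $\bH(\Pi)$ to be its module of global sections.

\begin{proposition}\label{prop:lift}
At every good point $y_0$ the specialization $\bH(\Pi)\to\rH(y_0)$ is surjective.
\end{proposition}

\begin{proof}
As $\cP$ is affinoid, we may replace it by a small polydisc around $y_0$. The perfect complex then has a direct summand $\mathcal C$ whose fiber at $y_0$ is the generalized eigenspace of our system, and such that the system does not occur at any point in the complementary summand. Shrinking again, we may assume that the terms of $\mathcal C$ are free and that its differentials vanish at $y_0$. Thus $\mathcal C^{q_m}$ has rank $\dim\rH(y_0)$.

At any good $y$, the group $\rH^{q_m}(\mathcal C_y)$ contains $\rH(y)$, which has this same dimension. So the two differentials adjacent to $\mathcal C^{q_m}$ vanish at $y$. By Lemma \ref{lem:dense} they vanish identically. Hence $\rH^{q_m}(\mathcal C)$ is free, with fiber $\rH(y)$ at every good point. By density again, the Hecke operators act on it through our eigensystem.
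\end{proof}

\subsection{The proof of Theorem \ref{thm:pairing}.}\label{sec:proofpairing}

We define $\bH(\Pi)$ using $\psi$ and $\bH(\Pi')$ using $\psi^{-1}$. In this section $\bar B$, $\Iw$ and $\delta$ also denote the product objects for $G\times H$, in which $H$ is embedded diagonally.

Let $z=(z_{m+1},z_m)$ be the integral point of $G\times H$ defined in \cite[\S1.3]{LLSS}. The map $(b,h)\mapsto bzh$ is an open immersion of $\bar B\times H$ in $G\times H$. We need two results about this open orbit.

\begin{itemize}
\item[(A)] (\cite[Theorem 1.6]{LLSS}) Consider the normalized principal series of $G(\Q_p)\times H(\Q_p)$ induced from characters $(\nu_a)$, $(\nu'_b)$ of $\bar B$. For a vector $\phi$, the integral $\int_{H(\Q_p)}\phi(zh)|\det h|^{s-1/2}dh$ equals the Rankin--Selberg integral at $s$ of its Jacquet--Whittaker function, multiplied by $\prod_{a+b\le m+1}\gamma(s,\nu_a\nu'_b,\be_p)$ and by a fixed monomial in the signs $\nu_a\nu'_b(-1)$. This is an identity of meromorphic functions of the parameters.

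\item[(B)] (\cite[Theorem 1.6]{JLS}) Assume (\ref{eq:interlace}), and realize $V_y\otimes V'_y$ by algebraic induction from $\bar B$. It contains a unique vector $v_j$ with $v_j(z)=1$ on which $H$ acts by $\det^{m-j}$. Fix a sign $\varepsilon$, and let $\eta_\infty$ be $x^{j-m}$ times the sign character with value $\varepsilon$ at $-1$. Pair $\rH_\infty(y)$ with $\rH'_\infty(y)$ using $v_j$ and the Rankin--Selberg integral twisted by $\eta_\infty$, divided by its $L$-factor. This pairing factors through the one pair of lines whose signs match $\varepsilon$, and it is non-zero there. For fixed $\varepsilon$ it depends on $j$ only through a fourth root of unity determined by $j$ modulo $4$.
\end{itemize}

\noindent{\it The construction of $\cI$.} For $\kappa\in\cW$ let $\kappa^\flat$ be the $p$-adic character of $\A^\ast/\Q^\ast\R_{>0}$ which is unramified outside $p$ and is $x\mapsto\kappa(x)x^{-m}$ on $\Z_p^\ast$. The open orbit is dense, so we can fix $h_0\in H(\Q_p)$ with $zh_0\in\bar B\Iw$. Let $\phi_\kappa$ be the function supported on $\bar Bzh_0K_{m,p}\subset\bar B\Iw$ and given there by
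$$\phi_\kappa(bzh)=\delta(b)\,\kappa^\flat(\det h)^{-1}\qquad(h\in h_0K_{m,p}).$$
It is locally analytic, uniformly for $\kappa$ in an affinoid, and $K_{m,p}$ acts on it by $(\kappa^\flat\circ\det)^{-1}$. So evaluation at $\phi_\kappa$, multiplied by $\kappa^\flat\circ\det$, is a morphism from $\cD_\psi\otimes\cD'_{\psi^{-1}}$ to a constant local system on $Y$. We set
$$\cI_0(\Phi,\Phi')(\kappa):=\int_Y(\kappa^\flat\circ\det)\cdot\bigl(\res\Phi\cup\Phi'\bigr)(\phi_\kappa).$$
This is defined locally on $\cP\times\cW_0$, and it glues because $\res$ is functorial.

\medskip
\noindent{\it Specialization at $p$.} Let $y$ be good, and write $\phi_0\otimes\Phi_y^p$ for the image of $\Phi$ in $\rH(y)$. Let $\phi\in\pi_{y,p}$ be supported on $\bar B\Iw$. The formula
$$\Phi[\phi](g)(v)=\Phi_y(g)\bigl((g_p^{-1}v)\cdot\phi\bigr)\qquad(v\in V_y)$$
defines a classical class with coefficients in $V_y^\vee$, at any level which fixes $\phi$. We claim that $\Phi[\phi]=\phi\otimes\Phi_y^p$.

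This is true for $\phi_0$. Let $\gamma=ut^r$ with $u\in\rN(\Z_p)$, and evaluate the identity $U_t^r\Phi=\delta(t)^r\Phi$ on functions supported in the support of $\gamma\phi_0$. Only the term of $\gamma$ survives in the iterate of (\ref{eq:Ut}), and we get $\Phi[\gamma\phi_0]=\gamma\Phi[\phi_0]$. The functions $\gamma\phi_0$ span the space of all our $\phi$, so the claim follows. The same holds for $\Phi'$.

\medskip
\noindent{\it The value at an admissible point.} Let $\kappa=j+\chi$. Let $\eta$ be the complex Hecke character with $p$-adic avatar $\kappa^\flat$, so that
$$L(\tfrac12,\pi_y\times\pi'_y\eta)=L(\Pi_y\otimes\Pi'_y\otimes\chi^{-1},j).$$
We have $\phi_\kappa=v_j\cdot\phi^{\rm sm}$, where $\phi^{\rm sm}(bzh)=\delta^{\rm sm}(b)\eta_p(\det h)^{-1}$ on the same support. By the claim, $\cI_0(\Phi,\Phi')(y,\kappa)$ is the symbol of the classical class $\phi^{\rm sm}\otimes\Phi_y^p\otimes\Phi_y'^p$, taken with respect to $v_j$ and $\eta$. By Propositions \ref{prop:eis} and \ref{prop:integral} it is given by a product of local Rankin--Selberg integrals, which we now list.

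At a prime outside $S\cup\{p,\ell\}$ we obtain the local $L$-factor.

At the primes of $S\cup\{\ell\}$ we use Lemma \ref{lem:local}. We obtain the linear forms $\lambda_v$, the $L$-factor at $\ell$ multiplied by $Q_\ell$, and the value of $\kappa^\flat$ at a fixed id\`ele. This last factor is a unit on $\cW$, and we define $\cI$ by dividing $\cI_0$ by it.

At $p$, the integral of $\phi^{\rm sm}\cdot\eta_p\circ\det$ over the open orbit is the volume of $K_{m,p}$. Apply (A) and (\ref{eq:interlace}), and insert the formulas for Tate's $\gamma$-factors. Up to this volume and a power of $\chi(-1)$, the local integral is the $L$-factor multiplied by $\mathcal E_p(\Pi_y\otimes\Pi'_y,j,\chi)$.

At infinity we apply (B), with $\varepsilon=(-1)^m\kappa(-1)$, which is constant on $\cW_0$. The $L$-factor is the product of the numbers $2(2\pi)^{h-j}(j-h-1)!$ over the Hodge numbers $h<j$.

We define $c_y$ as specialization, followed by the product of the $\lambda_v$ and of the projection to the line of $\rH_\infty(y)$ given by (B). We define $c'_y$ in the same way. The constants and roots of unity that remain make up $a_\infty(y,j)$. Since $\chi(-1)=(-1)^j\kappa(-1)$, they satisfy (i). Property (ii) follows from Lemma \ref{lem:local} and Proposition \ref{prop:lift}. \qed

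\section{$p$-Adic interpolation of cross-ratios.}\label{sec:cross}

We return to the setting of Theorem \ref{thm:main}. The constant $C$ will be large in terms of $p$, $n$ and the families, and we write ``generic'' for ``$C$-generic''.

Let $K=\Q(\sqrt{1-p})$. This field is unramified outside $S$, the prime $p$ splits in it, and its class number is less than $p$. So the projection $a\mapsto\langle a\rangle\in1+p\Z_p$, for $a\in K\subset\Q_p$ prime to $p$, extends uniquely to a character $\xi_0$ of ideals with values in $1+p\Z_p$. Let $\xi$ be a Hecke character of $K$ of infinity type $(k_0-1,0)$, unramified outside $2$. The theta series of the characters $\xi\xi_0^{k-k_0}$ form an ordinary family over the whole component of $k_0$ in $\cW$. We call it a \emph{CM family}.

Choose CM families $\boldsymbol\theta_i$ over $U_i$, attached to characters $\xi_i$. After twisting, we may assume that the orders of the $\xi_i/\xi_i^c$ on $(\cO_K\otimes\Z_2)^\ast$ have distinct positive $2$-adic valuations. This will keep Eisenstein series of weight one from appearing in \S\ref{sec:base}.

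For $T\subset\{1,\dots,n\}$ let $M_T$ be the tensor product of the $\bff_i$ for $i\in T$ and of the $\boldsymbol\theta_i$ for $i\notin T$. Let $\Omega_T$ be the product of their periods, with the exponents $e_i$, and put
$$\Lambda_T(x,j,\chi):=L^\ast(M_{T,x},j,\chi)/\Omega_T(x).$$
A critical integer $j$ of a pure representation of weight $\sw$ is \emph{safe} if $|j-\frac{\sw+1}2|\ge n$. We say that a meromorphic function on $U\times\cW_0$ \emph{interpolates} a quantity if it is regular, with that value, at every point $(x,j+\chi)$ with $x$ generic and $j$ safe for $M_x$.

\begin{theorem}\label{thm:cross}
For distinct $i,i'\in T$ there is a meromorphic function on $U\times\cW_0$ which interpolates
\begin{equation}\label{eq:cross}
\frac{\Lambda_T\cdot\Lambda_{T\setminus\{i,i'\}}}{\Lambda_{T\setminus\{i\}}\cdot\Lambda_{T\setminus\{i'\}}}.
\end{equation}
\end{theorem}

The quotient makes sense by the following lemma.

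\begin{lemma}\label{lem:safe}
Let $M$ be a twisted tensor product of at least one and at most $n$ newforms of level prime to $p$. Assume that $M$ is the tensor product of two automorphic representations. If $j$ is safe for $M$, then $L_\ell^\ast(M,j,\chi)\neq0$ for all $\chi$.
\end{lemma}

\begin{proof}
To the right of the center the Euler product converges absolutely. To the left, the Rankin--Selberg functional equation shows that $L(M\otimes\chi^{-1},j)\ne0$, because $j$ is critical. At any prime $v$, the Frobenius eigenvalues in the Euler factor have absolute values between $v^{(\sw-n)/2}$ and $v^{\sw/2}$. Hence the factors removed at $S$ do not vanish, and neither do $\mathcal E_p$ and $Q_\ell$.
\end{proof}

\subsection{Completing a pair to an interlacing pair.}

Let $(I,I')$ be a splitting. Remove from $\fc$ the hyperplanes $\epsilon\cdot w=0$, for non-zero $\epsilon\in\{0,\pm1\}^n$ supported on $I$ or on $I'$. We call the components of what remains the \emph{cells} of the splitting.

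Write $M_T=M\otimes M'$, where $M$ and $M'$ are the products over $I$ and $I'$. On a cell each of them has distinct Hodge numbers, and each is automorphic. For $n\le4$ this is the theorem of D.~Ramakrishnan on $\GL_2\times\GL_2$ (\cite{Ra}). In tame level one we use the theorem of L.~Dieulefait that a tensor product of level one eigenforms with distinct Hodge numbers is automorphic (\cite{Di}). The CM factors are then added by base change to $K$ and automorphic induction (\cite{AC}).

Put $s=4n(p-1)$.

\begin{lemma}\label{lem:complete}
Suppose that $(I,I')$ is $C$-regular at $x$, with $w\in\fc$, and that $j$ is critical for $M_x$. After possibly exchanging $I$ and $I'$, there are a polydisc $\Delta$, families $A,A'$ over $\Delta$ and an integer point $u\in\Delta$, all independent of $T$, with the following properties.
\begin{itemize}
\item[i.] The summands of $A$ and $A'$ are twisted CM families and one Tate twist. Their Hodge numbers are the coordinates of $\Delta$, and $\Delta$ is stable under translation of any coordinate by $p-1$.
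\item[ii.] The families $\Pi=M\oplus A$ and $\Pi'=M'\oplus A'$ over $U\times\Delta$ are nested, of ranks $m+1$ and $m$, where $m$ is bounded in terms of $n$.
\item[iii.] Let $(u',j')$ be an integer point whose coordinates are within $3s$ of those of $(u,j)$, with $j'$ critical for $M_x$. Then the points $(x,u',j'+\chi)$ of $U\times\Delta\times\cW_0$ are admissible, and $j'$ is safe for every pure summand of $M\otimes A'$, $A\otimes M'$ and $A\otimes A'$.
\end{itemize}
\end{lemma}

\begin{proof}
Mark on the real line a red point $h$ for each Hodge number $h$ of $M$, and a blue point $j-\frac12-h'$ for each Hodge number $h'$ of $M'$. The red points are the ends of concentric intervals, with center $c$ say, and the blue points are the ends of concentric intervals with center $c'$. The fact that $j$ is critical means that all these intervals together are totally ordered by inclusion. We may assume that the longest is red. Condition (\ref{eq:interlace}) says that the colors alternate along the line, and we add points to achieve this.

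Let $\varrho=\pm C/4$, with sign opposite to that of $c'-c$. Between two consecutive red intervals insert a blue one, whose ends are the midpoints of the two gaps shifted by $\varrho$. Between two consecutive blue intervals insert a red one in the same way, with shift $-\varrho$. Inside the shortest interval insert a single point of the other color, at the center shifted by the same rule. Round new red points to $\Z$ and new blue points to $\frac12+\Z$.

Each new interval corresponds to two Hodge numbers $u_1<u_2$. We attach to it a CM family of weight $u_2-u_1+1$, twisted by $-u_1$. To the single point we attach a Tate twist. The red summands form $A$ and the blue ones form $A'$. We let each new Hodge number vary in the smallest closed disc containing its class modulo $p-1$. This gives (i) and (ii).

The colors now alternate. Every gap in which we inserted a point has length at least $C$. So each new point is at distance at least $C/4-1$ from all the other points, which proves admissibility for $C$ large. For the product of a red and a blue summand, of weight $\sw$, the number $j-\frac{\sw+1}2$ is the blue center minus the red center. Up to rounding, it equals $\varrho$ for the summands of $M\otimes A'$ and $A\otimes M'$, and $2\varrho-(c'-c)$ for those of $A\otimes A'$. These numbers have absolute value at least $C/4$, and (iii) follows.
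\end{proof}

The pattern of colors depends only on the cell containing $w$. The same construction works with real numbers. It shows that the linear parts of the inequalities defining admissibility can be satisfied strictly above any real $(w,j)$ with $w$ in the cell and $|2j-\sw|<\min|\epsilon\cdot w|$. So Lemma \ref{lem:dense} applies to admissible points, with $j$ regarded as one more coordinate.

As an example, take the unbalanced triple product with $M=\bff_1\otimes\bff_2$ and $M'=\bff_3$. The intervals are red, red, blue. We add a blue interval and a red point, and obtain two Eisenstein families on $\GL_5$ and $\GL_4$.

\subsection{The proof of Theorem \ref{thm:cross}.}

Take a splitting with $i\in I$ and $i'\in I'$ which is $C$-regular at $x$, and a point $(x,j+\chi)$ with $j$ safe. Put $M_1=M$ and $M'_1=M'$. Let $M_0$ be obtained from $M$ by replacing $\bff_i$ by $\boldsymbol\theta_i$, and $M'_0$ from $M'$ by replacing $\bff_{i'}$ by $\boldsymbol\theta_{i'}$. Take $A,A',u$ as in Lemma \ref{lem:complete}.

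For $\mu$ large and $a,b\in\{0,1\}$, choose $\Phi_a\in\bH(M_a\oplus A)$ and $\Phi'_b\in\bH(M'_b\oplus A')$ on which $c_{(x,u)}$ and $c'_{(x,u)}$ do not vanish. Set
$$\cI_{ab}:=\frac{\cI(\Phi_a,\Phi'_b)}{Q_\ell(M_a\otimes M'_b)},\qquad \mathcal R:=\frac{\cI_{11}\,\cI_{00}}{\cI_{10}\,\cI_{01}}.$$
By Theorem \ref{thm:pairing} and Lemmas \ref{lem:safe} and \ref{lem:complete}, the numerator and denominator of each $\cI_{ab}$ are non-zero at $(x,u,j+\chi)$. At any admissible point where this is so, the value of $\cI_{ab}$ is $L^\ast(M_a\otimes M_b')$ multiplied by
$$\bigl[c_y(\Phi_a)L^\ast_\ell(M_a\otimes A')\bigr]\cdot\bigl[c'_y(\Phi'_b)L_\ell^\ast(A\otimes M'_b)\bigr]\cdot\bigl[a_\infty L_\ell^\ast(A\otimes A')\bigr].$$
Each bracket is independent of $a$ or of $b$, so it cancels in $\mathcal R$. The periods $\Omega_T$ cancel in (\ref{eq:cross}). Hence the value of $\mathcal R$ at such a point is (\ref{eq:cross}).

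It remains to see that $\mathcal R$ depends neither on the variable in $\Delta$ nor on our choices. Let $\mathcal R_1$ and $\mathcal R_2$ come from two sets of choices, possibly with different splittings, whose cells intersect. The points of $U\times\Delta_1\times\Delta_2\times\cW_0$ which are admissible for both are Zariski dense. Outside a divisor, $\mathcal R_1$ and $\mathcal R_2$ agree at these points, so $\mathcal R_1=\mathcal R_2$ on this product. Taking the same choices twice, we see that $\mathcal R$ is a function on $U\times\cW_0$. It depends only on the cell, and intersecting cells give the same function.

Finally, the union of the cells of all the splittings which separate $i$ from $i'$ is connected. Indeed, let $w\in\fc$ lie on exactly one of the hyperplanes $\epsilon\cdot w=0$, with $\epsilon\in\{0,\pm1\}^n$. The support of $\epsilon$ contains two distinct indices $i_1,i_2$. Some splitting separates both $i$ from $i'$ and $i_1$ from $i_2$. For $n=4$ this is because each condition excludes only one of the three splittings, and otherwise it is clear. The point $w$ lies in a cell of this splitting. So the union contains the complement, in the convex cone $\fc$, of finitely many subspaces of codimension two.

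Thus all cells give one function $\mathcal R$. Every generic $x$ has a $C$-regular splitting separating $i$ from $i'$, so $\mathcal R$ interpolates (\ref{eq:cross}). \qed

\section{Applications to the construction of the tensor product $p$-adic $L$-function.}\label{sec:L}

Theorem \ref{thm:cross} reduces the interpolation of $\Lambda_T$ to sets $T$ with at most one element. We treat these first, using the known theory for two families.

\subsection{The case of at most one family without complex multiplication.}\label{sec:base}

We recall two results.

\begin{theorem}[\cite{AI}, \cite{Lo}, {\cite[\S7.3]{GPR}}]\label{thm:RS}
Let $\bff$, $\bg$ be Coleman families. There is a function $\cL(\bff,\bg)$ of $(k,k',\kappa)$, analytic apart from finitely many poles in $k$, such that
$$\cL(\bff,\bg)(k,k',j+\chi)=L^\ast(f_k\otimes g_{k'},j,\chi)/\Omega(f_k)$$
whenever $k$ is large, $1\le k'\le j<k$, and $\bg$ specializes at $k'$ to a $p$-stabilization of a newform $g_{k'}$ of level prime to $p$.
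\end{theorem}

We shall need the shape of this function, which is
\begin{equation}\label{eq:RS}
\cL(\bff,\bg)=P\cdot\kappa(-1)\cdot\lambda_{\bff}\bigl(\bg^{[p]}\cdot E(\kappa-k',k-1-\kappa)\bigr).
\end{equation}
Here $\bg^{[p]}$ is the $p$-depletion, and $E(a,b)$ is the depleted nearly overconvergent Eisenstein family, for which $\nabla E(a,b)=E(a+1,b+1)$. The linear form $\lambda_\bff$ factors through the overconvergent projection, so it kills the image of $\nabla$. The factor $P$ is $\ri^{-1}(-1)^{k-k'}2^{k-1}N^{k+k'-2\kappa-2}$, with $N$ a common tame level, multiplied by the inverse Euler factors at $S$. The constants are computed in \cite[Proposition 2.10]{Lo} and \cite{CH}.\footnote{For odd $\chi$ we use the sign of \cite{CH}, which is that of Coates and Perrin-Riou. It differs by $\chi(-1)$ from the formula in the arXiv version of \cite{Lo}. It can be checked by taking for $g$ an Eisenstein series, when the formula must become a product of two Mazur--Tate--Teitelbaum formulas.}

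\begin{theorem}[\cite{Ka}, \cite{HiT}]\label{thm:Katz}
There is a constant $\varpi\in\C^\ast$, depending only on $K$ and $p$, with the following property. For every CM family $\bg$, the numbers $\varpi^{1-k}\Omega(g_k)$, for $k$ large in a closed disc, are the values of a meromorphic function on that disc.
\end{theorem}

Indeed, Hida's formula expresses the Petersson norm of the theta series of $\xi$ through $L(1,\xi/\xi^c)$. The two factors at $p$ in $\Omega(g_k)$ are those of Katz's $p$-adic $L$-function, and $\varpi$ collects the CM periods and the exponential factors.

\begin{proposition}\label{prop:base}
If $T$ has at most one element, then $\Lambda_T$ is interpolated by a meromorphic function on $U\times\cW_0$.
\end{proposition}

\begin{proof}
Choose $i$ with $T\subset\{i\}$, and let $\bff$ be the $i$-th factor of $M_T$. The product of the other factors is a sum of representations $\Ind_K^\Q\Psi$, one for each pair $\pm\epsilon$ of sign vectors indexed by the $l\ne i$. Here $\Psi$ is the product of the characters of the $\boldsymbol\theta_l$, conjugated when $\epsilon_l=-1$. Its infinity type $(a,b)$ satisfies $a-b=\sum_{l\ne i}\epsilon_lw_l$, and $\Psi\ne\Psi^c$ by our choice of the $\xi_l$.

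The characters $\Psi\,\mathrm{Nm}^{-b}$ and $\Psi^c\,\mathrm{Nm}^{-a}$ define CM families $\bg^+$ and $\bg^-$, of weights $1+a-b$ and $1+b-a$. On the chamber $\fc$ exactly one of the following holds.

\smallskip
{\it Case I: $|a-b|>w_i$.} The sign of $a-b$ is constant on $\fc$, and we may assume $a>b$. Then $\cL(\bg^+,\bff)$, taken at $\kappa-b$, interpolates $L^\ast(f\otimes\Ind\Psi)/\Omega(g^+)$.

\smallskip
{\it Case II: $|a-b|<w_i$.} The quantity $L^\ast(f\otimes\Ind\Psi)/\Omega(f)$ is given by $\cL(\bff,\bg^+)$ at $\kappa-b$ if $a\ge b$, and by $\cL(\bff,\bg^-)$ at $\kappa-a$ if $a\le b$. We claim that these two functions on $U\times\cW_0$ coincide. It suffices to check this at integer points with $k_i$ large and $r=b-a>0$. There $(g^-)^{[p]}=\nabla^r(g^+)^{[p]}$, as one sees on $q$-expansions. Leibniz' rule gives
$$\lambda_\bff\bigl((g^-)^{[p]}E\bigr)=(-1)^r\lambda_\bff\bigl((g^+)^{[p]}\nabla^rE\bigr).$$
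If $E$ is the Eisenstein series which occurs in (\ref{eq:RS}) for $\bg^-$, then $\nabla^rE$ is the one for $\bg^+$. The two factors $P$ agree, and the two factors $\kappa(-1)$ differ by $(-1)^r$. This proves the claim.

\smallskip
By (\ref{eq:ei}) we have $\sum_{\pm\epsilon}\max(w_i,|a-b|)=\sum_le_lw_l$ on $\fc$. Therefore Case II occurs $e_i$ times, and the sum of the $|a-b|$ in Case I is $\sum_{l\ne i}e_lw_l$. So the powers of $\varpi$ cancel in
$$\prod_{\text{Case I}}\Omega(g^+)\Big/\prod_{l\ne i}\Omega(\theta_l)^{e_l},$$
and this quotient is interpolated by Theorem \ref{thm:Katz}. Its product with the functions above interpolates $\Lambda_T$.
\end{proof}

\subsection{The definition of the $p$-adic $L$-function.}

By Proposition \ref{prop:base}, Theorem \ref{thm:cross} and induction on the size of $T$, every $\Lambda_T$ is interpolated by a meromorphic function. The divisions in the induction are allowed at all safe points, by Lemma \ref{lem:safe}. These functions are unique by Lemma \ref{lem:dense}.

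\begin{definition}
The function $\cL_p=\cL_p^\fc(\bff_1,\dots,\bff_n)$ is the meromorphic function on $U\times\cW$ which, on each $U\times\cW_0$, interpolates $\Lambda:=\Lambda_{\{1,\dots,n\}}$.
\end{definition}

As it stands, $\cL_p$ is a quotient whose denominator has zeros in the cyclotomic variable. This denominator may also vanish at central points. The last two sections deal with these problems.

\subsection{The poles.}

Take $T=\{1,\dots,n\}$ and the data of Lemma \ref{lem:complete}. Choose $\Phi,\Phi'$ with $\cI=\cI(\Phi,\Phi')\ne0$, as in the proof of Theorem \ref{thm:cross}. Write $Q_\ell$ for $Q_\ell(M_T)$, and define on $U\times\Delta\times\cW_0$ the meromorphic function
$$\cJ:=\cI/(Q_\ell\,\cL_p).$$
At admissible points Theorem \ref{thm:pairing} gives $\cI=\cJ^\ast Q_\ell\Lambda$, where
\begin{equation}\label{eq:Jstar}
\cJ^\ast:=\bigl[c_y(\Phi)c'_y(\Phi')a_\infty\Omega_T\bigr]\cdot\bigl[L_\ell^\ast(A\otimes\Pi')\bigr]\cdot\bigl[L_\ell^\ast(M\otimes A')\bigr].
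\end{equation}
So $\cJ$ is regular, with value $\cJ^\ast$, at admissible points with $x$ generic and $j$ safe.

Consider three commuting translations of $U\times\Delta\times\cW_0$. The first, $\tau_1$, adds $s$ to $\kappa$. The second, $\tau_2$, adds $s$ to $\kappa$ and to the Hodge numbers of $A$. The third, $\tau_3$, adds $s$ to $\kappa$ and to the Hodge numbers of $A'$. For $r=1,2,3$, the $r$-th bracket of (\ref{eq:Jstar}) is invariant under $\tau_r$. Hence the alternating product of the values of $\cJ^\ast$ over the eight vertices of a cube with edges $\tau_1,\tau_2,\tau_3$ equals $1$, whenever these values are defined and non-zero. By Lemma \ref{lem:dense} we obtain an identity of meromorphic functions:
\begin{equation}\label{eq:cube}
\prod_{r_1,r_2,r_3\in\{0,1\}}\bigl(\cJ\circ\tau_1^{r_1}\tau_2^{r_2}\tau_3^{r_3}\bigr)^{(-1)^{r_1+r_2+r_3}}=1 .
\end{equation}

Call a prime divisor of $U\times\cW_0$ \emph{vertical} if it is pulled back from $U$.

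\begin{proposition}\label{prop:poles}
All poles of $Q_\ell\cL_p$ are vertical.
\end{proposition}

\begin{proof}
We work over a closed disc $\cW_1\subset\cW_0$, large enough to be stable under $\tau_1$. Let $Z$ be a prime divisor of $U\times\cW_1$ which is not vertical. Its translates $Z_r=\tau_1^rZ$, for $r\in\Z$, are distinct. Otherwise every non-empty fiber of $Z\to U$ would be infinite, and so equal to $\cW_1$.

Let $\nu(r)$ be the order of $\cJ$ along $Z_r\times\Delta$. As $U\times\Delta\times\cW_1$ is affinoid, $\nu$ has finite support. Each of the three translations maps $Z_r\times\Delta$ to $Z_{r+1}\times\Delta$, so (\ref{eq:cube}) gives
$$\nu(r)-3\nu(r+1)+3\nu(r+2)-\nu(r+3)=0 .$$
Thus $\nu$ is a polynomial with finite support, and $\nu=0$. The order of $Q_\ell\cL_p$ along $Z$ is therefore the order of the analytic function $\cI$ along $Z\times\Delta$.
\end{proof}

The function $\cL_p$ does not depend on $\ell$, so we may now vary this prime.

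\begin{lemma}\label{lem:ell}
Let $x$ be generic and $\kappa\in\cW(\overline\Q_p)$. Then $Q_\ell(M_x,\kappa)\neq0$ for some prime $\ell\notin S\cup\{p\}$.
\end{lemma}

\begin{proof}
Let $\eta$ be the Galois character which sends geometric Frobenius at $\ell$ to $\kappa(\ell)/\ell$. Suppose the lemma fails. By Chebotarev's theorem, every Galois element has the eigenvalue $1$ on $M_x\otimes\eta^{-1}$. So the determinant vanishes on the Lie algebra of the image. The Sen operator lies in the $\C_p$-span of this Lie algebra (\cite{Se}), and hence it is singular. This means that $\kappa=h+1+\chi$ for some Hodge number $h$ of $M_x$ and some $\chi$ of finite order. Comparing complex absolute values of Frobenius eigenvalues gives $h=\sw/2$, which is impossible inside a chamber.
\end{proof}

\begin{corollary}\label{cor:poles}
There is a non-zero $d\in\cO(U)$ such that $d\,\cL_p\in\cO(U\times\cW)$ and $d(x)\ne0$ for every generic $x$.
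\end{corollary}

\begin{proof}
Let $Z$ be a pole of $\cL_p$ on $U\times\cW_0$ which is not vertical. By Proposition \ref{prop:poles}, every $Q_\ell$ vanishes on $Z$. In the standard coordinate of $\cW_0$, the function $Q_\ell$ is a power series with power-bounded coefficients in $\cO(U)$. The residual representations are constant on $U$, so its reduction is a non-zero power series over $\overline{\mathbb F}_p$. By Weierstrass preparation, the zero locus of $Q_\ell$ is finite and flat over $U$. Hence $Z$ has a $\overline\Q_p$-point above any generic $x$, contradicting Lemma \ref{lem:ell}.

So all the poles are vertical, and we take for $d$ the least common denominator over the components of $\cW$. For generic $x$, each $\{x\}\times\cW_0$ contains a safe point, at which $\cL_p$ is regular. Therefore $d(x)\ne0$.
\end{proof}

\subsection{Interpolation properties and the proof of Theorem \ref{thm:main}.}

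By Corollary \ref{cor:poles} and the definition of $\cL_p$, it only remains to compute $\cL_p(x,j+\chi)$ when $x$ is generic and $j$ is critical but not safe.

Choose $\ell$ with $Q_\ell(M_x,j+\chi)\ne0$, by Lemma \ref{lem:ell}. Apply Lemma \ref{lem:complete} at $(x,j)$, and let $z_0=(x,u,j+\chi)$. The other seven vertices of the cube based at $z_0$ have cyclotomic coordinate $j+rs+\chi$ with $1\le r\le3$. As $C$ is large and $s\ge2n$, the integers $j+rs$ are critical and safe for $M_x$.

By Lemma \ref{lem:complete}(iii), all eight vertices are admissible. By Lemma \ref{lem:safe}, the last two brackets of (\ref{eq:Jstar}) are non-zero at each of them. For $\mu$ large we can choose $\Phi$ and $\Phi'$ so that the first bracket is non-zero at each of them as well, since this asks only that finitely many non-zero linear forms do not vanish.

At the seven safe vertices $\cJ$ is regular, with the non-zero value $\cJ^\ast$. Both $\cJ$ and $\cJ^\ast$ satisfy (\ref{eq:cube}). It follows that $\cJ$ is regular at $z_0$, and that $\cJ(z_0)=\cJ^\ast(z_0)\ne0$. Therefore
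$$\cL_p(x,j+\chi)=\frac{\cI(z_0)}{Q_\ell(z_0)\,\cJ^\ast(z_0)}=\Lambda(x,j,\chi).$$
This completes the proof of Theorem \ref{thm:main}, and with it that of Corollary \ref{cor:triple}. \qed

\end{document}
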